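\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[left=3cm, right=3cm, top=3cm, bottom=3.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Asymptotic behavior and rigidity of minimizers of the elliptic system $\Delta u=W_u(u)$ without symmetry}
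\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Savin's theorem to the vector Allen--Cahn energy. If the minimal connection between two wells is unique, and either it is nondegenerate or the potential is analytic, then minimizers that are flat at infinity are one-dimensional in every dimension. No symmetry is assumed. In the nondegenerate case we find the optimal rate of convergence to the connection in general domains. For smooth potentials, uniqueness alone suffices in the plane and in no higher dimension.
\end{abstract}

\section{Introduction}
Let $W:\R^m\to[0,\infty)$ be a potential with several zeros. A basic question about the system
\begin{equation}\label{system}
\Delta u=W_u(u),\qquad u:\Omega\subseteq\R^n\to\R^m,\quad n\geq2,
\end{equation}
is whether a transition between two zeros across an asymptotically flat interface must depend on one variable only. For $m=1$ Savin \cite{sa} proved this for minimizers, and deduced that all entire minimizers are one-dimensional if $n\leq7$. The last statement fails for $n\geq8$ \cite{lww}. Savin's proof uses the comparison principle and the later proof of Wang \cite{wa} uses Modica's inequality. Neither tool is available for general systems, and the result can fail already for $n=2$ if there are two different minimal connections \cite{abg}, \cite{sc}, \cite{fu}.

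For general vector potentials we know of two kinds of positive results. Alikakos and Fusco \cite[Theorems 1.2 and 1.3]{af} treat every $n$, assuming that $W$ and $u$ have a reflection symmetry and that the symmetric connection is unique and nondegenerate. They obtain convergence to the connection away from $\partial\Omega$, and rigidity if $\Omega=\R^n$; see also \cite{af2}. Sandier and Sternberg \cite{ss} prove rigidity without symmetry for $n=m=2$ and three wells, assuming uniqueness of the minimal connections. For further results in the plane see \cite{fu}, \cite{ge}. Here we remove the symmetry in all dimensions, and we determine to what extent nondegeneracy can be removed as well.

\begin{definition}
Set $J_{\Omega}(v)=\int_{\Omega}\frac12|\nabla v|^2+W(v)$. A map $u\in C^2(\Omega;\R^m)\cap L^\infty$ is a \emph{minimizer} if $J_{\Omega'}(u)\leq J_{\Omega'}(u+v)$ for all open $\Omega'\Subset\Omega$ and all $v\in W^{1,2}_0(\Omega';\R^m)\cap L^\infty$.
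\end{definition}

Let $d_W$ be the distance on $\R^m$ with length element $\sqrt{2W(u)}\,|du|$. We assume:
\begin{description}
\item[${\bf H}_1$] $W\geq 0$ is of class $C^2$, the set $\mathcal A=\{W=0\}$ is finite, and $D^2W$ is positive definite on $\mathcal A$.
\item[${\bf H}_2$] $a_-\neq a_+$ belong to $\mathcal A$, and $\sigma:=d_W(a_-,a_+)<d_W(a_-,b)+d_W(b,a_+)$ for every other $b\in\mathcal A$.
\item[${\bf H}_3$] Up to translations there is exactly one $\bar u:\R\to\R^m$ with $\bar u(\pm\infty)=a_\pm$ and $J_\R(\bar u)=\sigma$.
\end{description}
We also consider two alternative conditions:
\begin{description}
\item[${\bf H}_4$] The kernel of $Tv=-v''+W_{uu}(\bar u)v$ in $W^{2,2}(\R;\R^m)$ is spanned by $\bar u'$.
\item[${\bf H}_4'$] $W$ is real analytic.
\end{description}
For $F\subset\R^n$ let $a_F$ equal $a_+$ on $F$ and $a_-$ elsewhere. We call $u:\R^n\to\R^m$ \emph{flat at infinity} if $u(R_k\,\cdot)\to a_{\{x\cdot\nu>0\}}$ in $L^1(B_1)$ for some unit vector $\nu$ and some sequence $R_k\to\infty$.

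\begin{theorem}\label{main}
Assume ${\bf H}_1$--${\bf H}_3$ and one of the following: ${\bf H}_4$, or ${\bf H}_4'$, or $n=2$. If a minimizer $u:\R^n\to\R^m$ is flat at infinity, then for some $h\in\R$
\[u(x)=\bar u(x\cdot\nu-h),\qquad x\in\R^n.\]
\end{theorem}

\begin{corollary}\label{seven}
Let $W$ be as in Theorem \ref{main}, with $\mathcal A=\{a_-,a_+\}$, and let $n\leq7$. Then every nonconstant minimizer on $\R^n$ has the form $\bar u(x\cdot\nu-h)$.
\end{corollary}

By \cite{lww} the bound $n\leq 7$ is sharp. The next result is the counterpart of \cite[Theorem 1.2]{af}, with no symmetry of $W$, $u$ or $\Omega$.

\begin{theorem}\label{rate}
Assume ${\bf H}_1$--${\bf H}_4$ and $W\in C^3$. Let $\Omega\subsetneq\R^n$ be open and let $u:\Omega\to\R^m$ be a minimizer with $|u|\leq M$. Suppose that for some $\delta,d_0>0$ and each choice of the sign
\begin{equation}\label{away}
|u(x)-b|\geq\delta\quad\text{for }\ b\in\mathcal A\setminus\{a_\pm\},\quad \pm x_1\geq d_0,\quad d(x,\partial\Omega)\geq d_0 .
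\end{equation}
Then there is $K=K(W,n,M,\delta,d_0)$ such that
\begin{equation}\label{est}
\min_{|h|\leq K}\ \sup_{y\in B_1(x)}|u(y)-\bar u(y_1-h)|\leq\frac{K}{d(x,\partial\Omega)}\qquad\text{if }\ d(x,\partial\Omega)\geq2 .
\end{equation}
\end{theorem}

The rate is optimal, so the exponential rate of \cite{af} is special to the symmetric setting. Indeed the minimizer $\bar u(x_1\cos\frac1R+x_2\sin\frac1R)$ satisfies \eqref{away} in $B_R$ with constants independent of $R$, and the left side of \eqref{est} at $x=0$ is at least $c/R$.

In view of \cite{ss} it is natural to expect that ${\bf H}_1$--${\bf H}_3$ suffice for Theorem \ref{main}. This is false in every dimension $n\geq3$.

\begin{theorem}\label{counter}
There is $W\in C^\infty(\R^8)$, even in $u_1$ and satisfying ${\bf H}_1$--${\bf H}_3$ with $\mathcal A=\{a_-,a_+\}$, such that for every $n\geq3$ there is a minimizer $u:\R^n\to\R^8$ which is flat at infinity and is not one-dimensional.
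\end{theorem}

We make no claim about connections of higher energy for this potential. We obtain no rate under ${\bf H}_4'$, and we do not treat the triple junctions of \cite[Theorem 1.5]{af}.

The proof of Theorem \ref{main} has two parts. We first show that at scale $R$ a minimizer is within a negative power of $R$ of an almost minimizer of the perimeter. This confines the interface to a neighborhood of a graph with sublinear growth. Quantitative comparisons with the sharp interface problem appear for $n=2$ in \cite{ss}, and our penalization is modeled on the selection principle of \cite{cl}. We then view $u$ as a map from $\R^{n-1}$ into a space of profiles with an effective potential, as in \cite{af}, and split off the translation, as in \cite{sc}, \cite{fu}. A Liouville argument based on harmonic approximation (compare \cite{wa}) concludes the proof. Analyticity enters through a theorem of Valette \cite{va}.

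Theorem \ref{main} and Corollary \ref{seven} are proved in Section \ref{sec-main}, Theorem \ref{rate} in Section \ref{sec-rate}, and Theorem \ref{counter} in Section \ref{sec-counter}.

\section{The proof of Theorem \ref{main}}\label{sec-main}
\subsection{Basic facts}
We write $x=(s,\xi)\in\R\times\R^{n-1}$. The letters $C,c,k$ denote positive constants that may change from line to line. Let $u$ be an entire minimizer. Elliptic estimates and comparison with a zero of $W$ give
\begin{equation}\label{energy}
|\nabla u|\leq C,\qquad J_{B_R(x)}(u)\leq CR^{n-1}\quad\text{for }R\geq1.
\end{equation}
Every map with limits $a_\pm$ has $J_\R\geq\sigma$. Hence $\bar u$ solves \eqref{system}, converges exponentially to $a_\pm$, and satisfies $|\bar u'|^2=2W(\bar u)$ and $\int|\bar u'|^2=\sigma$. We use three known results.

\medskip\noindent
{\bf (D)} \emph{The density estimate} \cite[Theorem A]{af2}, combined with the gradient bound. If $a\in\mathcal A$, $\delta>0$ is small and $|u(x)-a|\geq\delta$, then
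\[|B_R(x)\cap\{|u-a|>\delta/2\}|\geq c_\delta R^n\quad\text{for }R\geq1.\]
This estimate and \eqref{energy} also hold in a domain, for balls at distance at least $1$ from the boundary.

\medskip\noindent
{\bf (P)} \emph{Almost minimizers of the perimeter.} A set $F$ is a $\Lambda$-minimizer in a ball $B$ if $P(F,B)\leq P(G,B)+\Lambda|F\triangle G|$ whenever $F\triangle G\Subset B$. A sequence of $\Lambda_j$-minimizers with $\Lambda_j\to0$ subconverges in $L^1_{loc}$ to a perimeter minimizer \cite[Section 21.5]{ma}. Let $F$ be a $\Lambda$-minimizer in $B_{1/2}$, let $\Pi$ be a half-space, and put $\mu=|(F\triangle\Pi)\cap B_{1/2}|$. If $\mu+\Lambda+d(0,\partial\Pi)$ is small, then in a fixed smaller ball $F$ is the epigraph of a function $\varphi$ over $\partial\Pi$ with bounded $C^{1,1/4}$ norm \cite[Theorem 26.3]{ma}. We have $|\mathrm{div}((1+|\nabla\varphi|^2)^{-1/2}\nabla\varphi)|\leq\Lambda$ weakly. Linear interior estimates \cite[Theorems 8.17, 8.32]{gt} therefore give $\|\varphi\|_{C^{1,1/4}}\leq C(\mu+\Lambda)$ near the origin. Taking a tangent plane, we find a half-space $\Pi'$ with
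\begin{equation}\label{P}
|(F\triangle\Pi')\cap B_\theta|\leq C\theta^{n+1/4}(\mu+\Lambda)\quad\text{for }\ \theta\leq\theta_0(n).
\end{equation}

\noindent
{\bf (V)} \emph{The Lipschitz conic structure theorem} \cite[Theorem 3.4.1]{va}. Let $X\subset\R^N$ be bounded and subanalytic, with $0\in X$. For small $\ep>0$ there is a norm preserving Lipschitz homeomorphism $\mathsf H$ from the cone over $X\cap\partial B_\ep$ onto $X\cap\bar B_\ep$ such that $r_\tau(x)=\mathsf H(\tau\mathsf H^{-1}(x))$ is $C\tau$-Lipschitz in $x$, for $\tau\in[0,1]$.

\subsection{Replacement lemmas}
Fix $x_0$ and a large $R$, and set $\ep=1/R$, $\lambda=\ep^{1/7}$. In this subsection $u$ stands for $u(x_0+R\,\cdot)$. It minimizes $J^\ep(v,\Omega)=\int_\Omega\frac\ep2|\nabla v|^2+\frac1\ep W(v)$, and $J^\ep(u,B_1)\leq C$. Put $S_r=B_{r+\lambda}\setminus B_r$.

\begin{lemma}\label{upper}
For $\frac12\leq r\leq1-\lambda$ and every set $F$ of finite perimeter,
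\[J^\ep(u,B_r)\leq\sigma P(F,B_{r+\lambda})+\frac C\lambda\int_{S_r}|u-a_F|^2+C\lambda .\]
\end{lemma}
\begin{proof}
We may assume $P:=P(F,B_{r+\lambda})\leq C$. On $B=B_{r+\lambda/2}$ let $g$ be the mollification of $\chi_F$ at scale $\lambda^3$. Then
\[\int_B|\nabla g|\leq P,\qquad\int_B|g-\chi_F|\leq C\lambda^3,\qquad|\nabla g|\leq C\lambda^{-3},\qquad|D^2g|\leq C\lambda^{-6}.\]
Thus $\Sigma=\{x\in B:|g-\chi_F|\geq\lambda/2\}$ has measure at most $C\lambda^2$. For $t\in(\lambda,1-\lambda)$ define
\[\rho=\sqrt{1+|\nabla g|^2},\qquad z=\frac{g-t}{\ep\rho},\qquad v_t=\bar u(z).\]
Since $\ep|\nabla z|\leq1+C\lambda|z|$, the energy density of $v_t$ is at most $\ep^{-1}|\bar u'(z)|^2(1+C\lambda|z|)^2$. For fixed $x$ its integral in $t$ is at most $(\sigma+C\lambda)\rho$, and $\int_\Sigma\rho\leq P+C\lambda^2$. Outside $\Sigma$ we have $|z|\geq c\lambda^{-3}$, with $z>0$ exactly on $F$. There both the energy density and $|v_t-a_F|$ are exponentially small. Averaging in $t$, we find $v=v_t$ with
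\[J^\ep(v,B)\leq\sigma P+C\lambda,\qquad\int_B|v-a_F|^2\leq C\lambda^2 .\]
The set $B\setminus B_r$ contains at least $\lambda/4\ep$ disjoint shells of width $\ep$. On one of them, say $S$,
\[J^\ep(u,S)+J^\ep(v,S)+\frac1\ep\int_S|u-v|^2\leq C\lambda+\frac C\lambda\int_{S_r}|u-a_F|^2 .\]
Interpolate linearly across $S$ between $v$ inside and $u$ outside. Since $\sqrt W$ is locally Lipschitz, the energy in $S$ is bounded by a multiple of the left side. Minimality gives the result.
\end{proof}

For the lower bound we need two functions on $\R^m$. Fix a small $\varrho>0$ and a continuous $\chi:\R^m\to[0,1]$ which vanishes on the balls $B_\varrho(b)$, $b\in\mathcal A\setminus\{a_-,a_+\}$, and equals $1$ outside the balls $B_{2\varrho}(b)$. Let $\phi$ be the minimum of $\sigma$ and the distance from $a_-$ in the metric $\chi\sqrt{2W}|du|$. In this metric a path from $a_-$ to $a_+$ that meets some $B_{2\varrho}(b)$ has length at least
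\[\min_b\,(d_W(a_-,b)+d_W(b,a_+))-C\varrho^2>\sigma .\]
Hence $\phi(a_+)=\sigma$. Let $\psi\geq0$ be smooth, supported in the balls $B_\varrho(b)$, positive at their centers, and such that $|D\psi|\leq\sqrt{2W}$. If there are only two wells, $\psi=0$. Then
\begin{equation}\label{calib}
|\nabla\phi(u)|+|\nabla\psi(u)|\leq\tfrac\ep2|\nabla u|^2+\tfrac1\ep W(u).
\end{equation}

\begin{lemma}\label{select}
There is $\eta>0$ such that, if $\int_{B_1}\psi(u)\leq\eta$, then some $\sqrt\lambda$-minimizer $F$ in $B_{1/2}$ satisfies $\int_{B_{1/2}}|u-a_F|^2\leq C\sqrt\lambda$.
\end{lemma}
\begin{proof}
Given $r$, the coarea formula provides $t\in(\lambda,\sigma-\lambda)$ such that $E=\{\phi(u)>t\}$ satisfies the first of the inequalities
\begin{equation}\label{level}
\sigma P(E,B_{r+\lambda})\leq\int_{B_{r+\lambda}}|\nabla\phi(u)|+C\lambda,\qquad|u-a_E|^2\leq C\psi(u)+\frac C\lambda W(u).
\end{equation}
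The second holds because $|\phi-\phi(a_\pm)|\leq CW$ near $a_\pm$, while $\psi+W\geq c$ away from $a_\pm$ on the range of $u$. Recall also that $\int_{B_1}W(u)\leq C\ep$.

We first show that the other phases are negligible. Let $m(r)=\int_{B_r}\psi(u)$. Lemma \ref{upper} with $F=E$, \eqref{calib} and \eqref{level} give
\[\int_{B_r}|\nabla\psi(u)|\leq J^\ep(u,S_r)+\frac C\lambda\int_{S_r}\psi(u)+C\lambda .\]
For $\frac34\leq\rho<\rho'\leq1$, averaging over $r\in(\rho,\rho'-\lambda)$ yields
\[\int_{B_\rho}|\nabla\psi(u)|\leq C\,\frac{m(\rho')+\lambda}{\rho'-\rho};\]
this is trivial if $\rho'-\rho\leq2\lambda$. Since $\psi(u)\leq C\psi(u)^{n/(n-1)}+CW(u)$, the Sobolev inequality shows that $m_j=m(\frac34+2^{-j-2})$ satisfies $m_{j+1}\leq C^{j+1}(m_j+\lambda)^{n/(n-1)}$. If $\eta$ is small and all $m_j\geq\lambda$, this forces $m_j\to0$, which is absurd. Thus $m(\frac34)\leq\lambda$.

We can now choose $r\in(\frac12,\frac34-\lambda)$ with $J^\ep(u,S_r)+\lambda^{-1}\int_{S_r}\psi(u)\leq C\lambda$. Take the corresponding $E$, and let $F$ minimize $P(F,B_{r+\lambda})+\sqrt\lambda\,|F\triangle E|$ among the sets equal to $E$ outside $B_r$. Then $F$ is a $\sqrt\lambda$-minimizer in $B_{1/2}$. By \eqref{calib}, \eqref{level} and Lemma \ref{upper},
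\[\sigma P(E,B_{r+\lambda})\leq J^\ep(u,B_r)+C\lambda\leq\sigma P(F,B_{r+\lambda})+C\lambda .\]
Hence $|F\triangle E|\leq C\sqrt\lambda$. Finally $\int_{B_{1/2}}|u-a_E|^2\leq C\lambda$ by \eqref{level}.
\end{proof}

\subsection{The location of the interface}
We return to the original variables. From now on $u$ is flat at infinity with $\nu=e_1$.

\begin{proposition}\label{trap}
Assume ${\bf H}_1$--${\bf H}_3$ and set $\gamma=1/(14n)$. There is a Lipschitz function $h_0:\R^{n-1}\to\R$ such that $|h_0(\xi)-h_0(\xi')|\leq C(1+|\xi-\xi'|)^{1-\gamma}$ and
\begin{equation}\label{decay}
|u-a_\pm|+|\nabla u|+|D^2u|\leq Ce^{-k|s-h_0(\xi)|}\quad\text{for }\pm(s-h_0(\xi))\geq0 .
\end{equation}
\end{proposition}
\begin{proof}
Fix $\delta_0$ so small that the balls $B_{\delta_0}(a_\pm)$ are disjoint and $(p-a_\pm)\cdot W_u(p)\geq c|p-a_\pm|^2$ on them. Let $I$ be the set where $u$ lies in neither ball. It is not empty, since $u$ is flat at infinity. For $x_0\in I$ put
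\[\bff(R)=\inf_{\Pi}R^{-n}\int_{B_R(x_0)}|u-a_\Pi|^2,\]
the infimum being over all half-spaces. By (D), if $\int_{B_R(x_0)}|u-a_\Pi|^2\leq\mu R^n$ with $\mu$ small and $R$ large, then
\begin{equation}\label{near}
d(x,\partial\Pi)\leq C(1+\mu^{1/n}R)\quad\text{for }x\in I\cap B_{R/2}(x_0).
\end{equation}
Also $\psi(u)\leq C|u-a_\Pi|^2$. So if $\bff(R)$ is small and $R$ is large, we can apply Lemma \ref{select} and then \eqref{P}, with $\mu+\Lambda\leq C(\bff(R)+R^{-1/14})$. This gives
\[\bff(\theta R)\leq C\theta^{1/4}\bff(R)+C\theta^{-n}R^{-1/14}.\]
Fix $\theta$ with $C\theta^{1/4}\leq\frac12$. We have $\bff(R_k/2)\to0$. Iterating downwards from the radius $R_k/2$ and letting $k\to\infty$, we obtain $\bff(R)\leq CR^{-1/14}$ for all $R\geq1$, with $C$ independent of $x_0\in I$.

Choose half-spaces $\Pi_R$ that realize this bound, with inner normals $\nu_R$. For large $R$ their boundaries meet $B_{R/4}(x_0)$ by \eqref{near}. Hence $|\nu_R-\nu_{R'}|\leq CR^{-1/14}$ for $R\leq R'\leq2R$. So $\nu_R$ converges, necessarily to $e_1$, and $|\nu_R-e_1|\leq CR^{-1/14}$. Now \eqref{near}, with $R$ a large multiple of $1+|x-x_0|$, gives $|s-s_0|\leq C(1+|x-x_0|)^{1-\gamma}$. Therefore
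\begin{equation}\label{sub}
|s-s_0|\leq C(1+|\xi-\xi_0|)^{1-\gamma}\quad\text{for all }(s,\xi),(s_0,\xi_0)\in I .
\end{equation}
The two regions $\pm(s-s_0)>C(1+|\xi-\xi_0|)^{1-\gamma}$ are connected and miss $I$. Flatness at infinity shows that $|u-a_\pm|<\delta_0$ on them. In particular each line $\R\times\{\xi\}$ meets $I$. Let $h_0$ be the mollification at unit scale of $\xi\mapsto\max\{s:(s,\xi)\in I\}$. By \eqref{sub} it is Lipschitz, it has the stated growth, and $|u-a_\pm|<\delta_0$ for $\pm(s-h_0)>C$. There $\Delta|u-a_\pm|^2\geq c|u-a_\pm|^2$. The maximum principle and Schauder estimates give \eqref{decay}.
\end{proof}

\subsection{The effective potential}
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote the inner product and the norm of $L^2(\R;\R^m)$, and $\|\cdot\|_1$ the norm of $W^{1,2}(\R;\R^m)$. Define
\[\cW(v)=J_\R(v)-\sigma\quad(v\in\bar u+W^{1,2}),\qquad\be_u(\xi)=\tfrac12\|\nabla_\xi u(\cdot,\xi)\|^2+\cW(u(\cdot,\xi)),\]
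and write $\be=\be_u$. By ${\bf H}_3$, $\cW\geq0$ vanishes exactly on the curve $\mathcal M=\{\bar u(\cdot-h):h\in\R\}$. We must show that $\be\equiv0$. Cutting off in $s$, as in \cite{af}, we see that for each ball $O\subset\R^{n-1}$
\begin{equation}\label{cyl}
\int_O\be_u\leq\int_O\be_v\quad\text{whenever }v-u\in W_0^{1,2}(\R\times O)\cap L^\infty .
\end{equation}

\begin{lemma}\label{coord}
There is a Lipschitz function $h$ with $|h-h_0|\leq C$ such that $V(s,\xi)=u(s+h(\xi),\xi)$ and $q(\xi)=\|V(\cdot,\xi)-\bar u\|_1$ satisfy:
\begin{description}
\item[(i)] $q+\be\leq C$ and $|\nabla h|^2+\|\nabla_\xi V\|^2\leq C\be$;
\item[(ii)] for each $\eta>0$, $\cW(V)\geq c_\eta>0$ where $q\geq\eta$;
\item[(iii)] $\langle V-\bar u,\bar u'\rangle=0$ where $q$ is small.
\end{description}
\end{lemma}
\begin{proof}
Let $q_0(\xi)$ be the $L^2$ distance from $u(\cdot,\xi)$ to $\mathcal M$. For a small $\eta_0$, where $q_0<3\eta_0$ there is a unique nearest point $\bar u(\cdot-h_1(\xi))$. It satisfies the orthogonality relation, and differentiating this relation gives $|\nabla h_1|\leq C\|\nabla_\xi u\|$. By \eqref{decay}, $|h_1-h_0|\leq C$. Set $h=h_0+\beta(q_0)(h_1-h_0)$, where $\beta$ is a cutoff equal to $1$ on $[0,\eta_0]$ and to $0$ on $[2\eta_0,\infty)$. Then $h$ is Lipschitz and (iii) holds.

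By \eqref{decay} the profiles $V(\cdot,\xi)$ are bounded and relatively compact in $\bar u+W^{1,2}$. If $\cW(V(\cdot,\xi_j))\to0$, a subsequence converges to a point of $\mathcal M$. Then eventually $h=h_1$, so the limit is $\bar u$. This proves (ii). It follows that $\be\geq c$ where $q_0\geq\eta_0$. Elsewhere $h=h_1$, and (i) follows.
\end{proof}

\begin{lemma}\label{flux}
The field $\mathcal F=\langle\nabla_\xi u,u_s\rangle$ is divergence free, and
\begin{equation}\label{F}
\mathcal F=\nabla(\ell-\sigma h)+O(q\sqrt\be),\qquad\ell:=\langle V-\bar u,\bar u'\rangle=O(q).
\end{equation}
\end{lemma}
\begin{proof}
As in the Hamiltonian identities of \cite{gu},
\[\mathrm{div}\,\mathcal F=\int_\R\partial_s\big(W(u)-\tfrac12|u_s|^2+\tfrac12|\nabla_\xi u|^2\big)\,ds=0.\]
Moreover $\mathcal F=\langle\nabla_\xi V,V_s\rangle-\|V_s\|^2\nabla h$. Replace $V_s$ by $\bar u'$ and use Lemma \ref{coord}.
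\end{proof}

The next lemma is the only place in the proof where ${\bf H}_4$ or ${\bf H}_4'$ is used.

\begin{lemma}\label{retract}
Assume ${\bf H}_4$ or ${\bf H}_4'$, and let $\mathcal K=\{V(\cdot,\xi):\xi\in\R^{n-1}\}$. There is a bounded map $\cR:[0,1]\times\mathcal K\to\bar u+W^{1,2}$ with $\cR(0,v)=\bar u$, $\cR(1,v)=v$ and
\begin{gather}
\|\cR(\tau,v)-\cR(\tau',v')\|\leq C\|v-v'\|+C|\tau-\tau'|\,\|v-\bar u\|,\label{lip}\\
\cW(\cR(\tau,v))\leq C\,\cW(v).\label{pot}
\end{gather}
\end{lemma}
\begin{proof}
By Lemma \ref{coord}(ii) it suffices to check \eqref{pot} for $\|v-\bar u\|_1$ small, and then $v-\bar u\perp\bar u'$. The operator $T$ is nonnegative because $\bar u$ is minimal, and its essential spectrum is positive by ${\bf H}_1$. So $\ker T$ has finite dimension, and $\langle Tz,z\rangle\geq c\|z\|_1^2$ on $\mathcal Z=W^{1,2}\cap(\ker T)^\perp$. Under ${\bf H}_4$ this gives $\cW(v)\geq c\|v-\bar u\|_1^2$, and we take $\cR(\tau,v)=\bar u+\tau(v-\bar u)$.

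Assume ${\bf H}_4'$ and $N:=\ker T\cap\{\bar u'\}^\perp\neq\{0\}$. The functional $\cW$ is analytic near $\bar u$. The implicit function theorem gives an analytic map $\Psi$ from a neighborhood of $0\in N$ to $\mathcal Z$, with $\Psi(0)=0$, such that $D\cW(\bar u+y+\Psi(y))$ vanishes on $\mathcal Z$. Put $f(y)=\cW(\bar u+y+\Psi(y))$. For small $y\in N$ and $z\in\mathcal Z$,
\begin{equation}\label{LS}
f(y)+c\|z\|_1^2\leq\cW(\bar u+y+\Psi(y)+z)\leq f(y)+C\|z\|_1^2 .
\end{equation}
Near $\bar u$, the curve $\mathcal M$ meets $\bar u+\{\bar u'\}^\perp$ only at $\bar u$. Thus $f(y)>0$ for small $y\neq0$.

Apply (V) to the union $X\subset N\times\R$ of the graphs of $f$ and of the zero function over a small closed ball. These graphs meet only at the origin. Since $r_\tau(x)$ is continuous in $\tau$ and has norm $\tau|x|$, the map $r_\tau$ preserves each graph. Define $\rho_\tau$, for $|y|\leq\eta$ with $\eta$ small, by $r_\tau(y,f(y))=(\rho_\tau(y),f(\rho_\tau(y)))$. The last coordinate of $r_\tau(y,0)$ vanishes, so
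\begin{equation}\label{mono}
f(\rho_\tau(y))\leq|r_\tau(y,f(y))-r_\tau(y,0)|\leq Cf(y).
\end{equation}
Moreover $\rho_0=0$, $\rho_1=\mathrm{id}$, and $|\rho_\tau(y)-\rho_{\tau'}(y')|\leq C|y-y'|+C|\tau-\tau'||y|$.

Given $v$, let $y$ be the point of $\{y\in N:\|y\|\leq\eta\}$ nearest to $v-\bar u$ in $L^2$, and let $z=v-\bar u-y-\Psi(y)$. Set
\[\cR(\tau,v)=\bar u+\rho_\tau(y)+\Psi(\rho_\tau(y))+\tau z .\]
This map is bounded and satisfies \eqref{lip}. If $v$ is close to $\bar u$ then $z\in\mathcal Z$, and \eqref{pot} follows from \eqref{LS} and \eqref{mono}.
\end{proof}

For balls $B_R\subset\R^{n-1}$ with a fixed center, let $h_R$ be the mean of $h$ on $B_R$ and set
\[\bE(R)=R^{3-n}\int_{B_R}\be,\qquad H(R)^2=\frac1{|B_R|}\int_{B_R}|h-h_R|^2,\qquad D(R)^2=\frac1{|B_R|}\int_{B_R}q^2 .\]

\begin{lemma}\label{cacc}
Under ${\bf H}_4$ or ${\bf H}_4'$, $\ \bE(R)\leq\frac18\bE(2R)+C\big(H(2R)^2+D(2R)^2\big)$.
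\end{lemma}
\begin{proof}
Divide $B_{2R}\setminus B_R$ into $L$ shells of equal width, and choose one, $S$, with $\int_S\be\leq L^{-1}\int_{B_{2R}}\be$. Let $\tau(\xi)$ be $0$ in the ball enclosed by $S$, $1$ outside $S$ and this ball, and radially linear on $S$. Use in \eqref{cyl} the map
\[v(s,\xi)=\cR(\tau,V(\cdot,\xi))\big(s-h_{2R}-\tau(h-h_{2R})\big).\]
Where $\tau=0$ we have $\be_v=0$, and where $\tau=1$ we have $v=u$. On $S$, Lemmas \ref{coord} and \ref{retract} give $\be_v\leq C\be+CL^2R^{-2}(|h-h_{2R}|^2+q^2)$ with $C$ independent of $L$. Take $L$ large.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main} and of Corollary \ref{seven}}
Assume first ${\bf H}_4$ or ${\bf H}_4'$. Since $\bE(R)\leq CR^2$, iteration of Lemma \ref{cacc} gives
\begin{equation}\label{sum}
\bE(R)\leq C\sum_{j\geq1}8^{-j}\big(H(2^jR)^2+D(2^jR)^2\big).
\end{equation}
By Proposition \ref{trap}, $H(R)\leq CR^{1-\gamma}$ for $R\geq1$. So the mean of $\be$ on $B_R$ tends to zero, and Lemma \ref{coord} implies $D(R)\to0$ as $R\to\infty$.

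We claim that $H(R)\to0$. If not, take $r_k\to\infty$ with $H(r_k)\geq c$. Put $\mu=1-\gamma/2$ and let $\rho_k$ maximize $R^{-\mu}H(R)$ on $[r_k,\infty)$. Then $H_k:=H(\rho_k)\geq c$ and $H(L\rho_k)\leq L^\mu H_k$ for $L\geq1$. By \eqref{sum}, $\bE(L\rho_k)\leq C_LH_k^2$. Hence the functions
\[g_k(\xi)=H_k^{-1}\big(h(\rho_k\xi)-h_{\rho_k}\big)\]
are bounded in $W^{1,2}_{loc}$, and a subsequence converges in $L^2_{loc}$ to some $g$. For $\varphi\in C_c^\infty(B_L)$, Lemma \ref{flux} gives
\begin{equation}\label{harm}
\Big|\int g_k\Delta\varphi\Big|\leq C_\varphi H_k^{-1}D(L\rho_k)\big(1+\bE(L\rho_k)^{1/2}\big)\to0 .
\end{equation}
Thus $g$ is harmonic. Its mean square oscillation on $B_L$ is at most $L^{2\mu}$ with $\mu<1$, so $g$ is constant. But this oscillation equals $1$ on $B_1$. The claim follows.

Now \eqref{sum} gives $\bE(R)\to0$. On the other hand $\bE$ is nondecreasing. This is clear for $n\leq3$. For $n\geq4$, \eqref{cyl} with $v=u(s,R\xi/|\xi|)$ gives $\int_{B_R}\be\leq\frac R{n-3}\int_{\partial B_R}\be$, which is the same statement. Therefore $\be\equiv0$.

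Next let $n=2$ and assume only ${\bf H}_1$--${\bf H}_3$. Let $\xi_+-\xi_-\geq4$. On a unit interval at each end of $(\xi_-,\xi_+)$ interpolate linearly between $u(\cdot,\xi_\pm)$ and $\bar u(\cdot-h(\xi_\pm))$. In between use $\bar u(s-l(\xi))$ with $l$ affine. By \eqref{cyl},
\begin{equation}\label{plane}
\mathcal E:=\int_{\xi_-}^{\xi_+}\be\leq C\Big(q(\xi_-)^2+q(\xi_+)^2+\frac{|h(\xi_+)-h(\xi_-)|^2}{\xi_+-\xi_-}\Big).
\end{equation}
Taking $\xi_\pm=\pm R$ gives $\int_{-R}^R\be=o(R)$. So $D(R)\to0$, and the constant $\mathcal F=O(\sqrt\be)$ vanishes. Now choose $\xi_\pm$ with $\pm\xi_\pm\in[R,2R]$ and $q(\xi_\pm)\to0$. Integration of \eqref{F} gives $|h(\xi_+)-h(\xi_-)|^2\leq o(1)+o(R)\,\mathcal E$. Then \eqref{plane} reads $\mathcal E\leq o(1)(1+\mathcal E)$, and again $\be\equiv0$. This proves Theorem \ref{main}. \qed

\medskip
To prove Corollary \ref{seven} we show, using only ${\bf H}_1$--${\bf H}_3$, that $u$ is flat at infinity. Here $\psi=0$, so Lemma \ref{select} applies on all large balls. By (P) and a diagonal argument, $u(R_k\,\cdot)\to a_F$ in $L^1_{loc}$ along some sequence, where $F$ minimizes the perimeter in $\R^n$. Since $u$ is not constant, (D) shows that $F$ and its complement have positive density at the origin. For $n\leq7$ such a set is a half-space \cite[Theorem 17.3]{gi}. \qed

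\begin{remark}
The minimizers of \cite{af} are minimal only among symmetric maps. Suppose that $\bar u$ is the unique minimizer of $J_\R$ in that class. Then \cite[Theorem 1.1]{af} gives \eqref{decay} with $h_0=0$, and the arguments from \eqref{cyl} onwards apply within the symmetric class, with $h\equiv0$. So analyticity of $W$ can replace nondegeneracy in \cite[Theorem 1.3]{af} as well.
\end{remark}

\section{The proof of Theorem \ref{rate}}\label{sec-rate}
\begin{description}\item[Step 1]\end{description}
Consider a ball $B_\rho(x)$ in which $u$ stays $\delta$-away from all zeros other than $a_\pm$. By \eqref{energy}, $|u-a_\pm|>\delta_0/2$ only on a subset of measure at most $C\rho^{n-1}$. If $\rho$ is large, (D) gives $|u(x)-a_\pm|<\delta_0$. As in Proposition \ref{trap}, it follows that $u-a_\pm$ and its derivatives up to order three are bounded by $Ce^{-k\min\{|s|,d(x,\partial\Omega)\}}$ for $\pm s\geq0$ and $d(x,\partial\Omega)\geq1$. So it remains to prove \eqref{est} at $x=(s_0,\xi_0)$ when $R=d(x,\partial\Omega)/10$ is large and $|s_0|\leq R$. We may take $\xi_0=0$.

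On $\R\times B_{2R}$ replace $u$ by $a_\pm+\beta(|s|/R)(u-a_\pm)$ for $\pm s\geq0$, where $\beta$ is a smooth cutoff equal to $1$ on $[0,\frac32]$ and to $0$ on $[2,\infty)$. We still call this map $u$. It satisfies \eqref{system} and the differentiated system up to errors $O(e^{-kR})$ in $L^2(ds)$. Define $h,V,q,\be$ as before, with $h_0=0$. Lemmas \ref{flux} and \ref{cacc} hold on balls of radius at least $1$ contained in $B_R$, up to errors $O(e^{-kR})$. For Lemma \ref{cacc}, note that under ${\bf H}_4$ the competitor decays exponentially in $s$. It can therefore be joined to the original minimizer at $|s|=R$ at such a cost.

Put $p=\|\nabla_\xi u\|^2$. By compactness of minimizers and Theorem \ref{main}, $p$ and $q$ tend to zero uniformly on $B_{2R}$ as $R\to\infty$.

\begin{description}\item[Step 2]\end{description}
Pair the equation with the appropriate translate of $z=V-\bar u$, which is orthogonal to $\bar u'$. Since $\langle-V_{ss}+W_u(V),z\rangle=\langle Tz,z\rangle+O(q^3)\geq cq^2$, we obtain
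\begin{equation}\label{q}
q(\xi)\leq C\|\Delta_\xi u(\cdot,\xi)\|+Ce^{-kR}\leq C\sup_{B_1(\xi)}\sqrt p+Ce^{-kR}.
\end{equation}
The second inequality follows by summing over unit cubes the interior gradient estimates for the linear system satisfied by $\nabla_\xi u$. The same system, $T\geq0$ and $W\in C^3$ give
\[\tfrac12\Delta p\geq\|D_\xi^2u\|^2-Cqp-Ce^{-kR}.\]
With the first inequality in \eqref{q} we get an inequality of the type used for harmonic maps in \cite{sch}:
\begin{equation}\label{boch}
\Delta p\geq-Cp^2-Ce^{-kR}.
\end{equation}

\begin{description}\item[Step 3]\end{description}
Let $2N$ be the maximum of $(R-|\xi|)\sqrt{p(\xi)}$ on $\bar B_R$, attained at $\xi_*$. We claim that $N\leq C$. Otherwise there is a sequence of minimizers with $N\to\infty$. Then $R\to\infty$ and $l:=p(\xi_*)^{-1/2}\to\infty$, with $l\leq R$. On $B_{Nl}(\xi_*)$ we have $p\leq4l^{-2}$. By \eqref{q}, on $B_{Nl-1}(\xi_*)$ we have $q+|\nabla h|+\sqrt\be\leq C/l$.

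The functions $h(\xi_*+l\,\cdot)$ are uniformly bounded and uniformly Lipschitz. As in \eqref{harm}, a subsequence converges locally uniformly to a harmonic function on $\R^{n-1}$, which is bounded and hence constant. So, for balls centered at $\xi_*$, $H(2^jl)+D(2^jl)\to0$ for each $j$. Lemma \ref{cacc} gives $\bE(l)\leq8^{-j}C4^j+o(1)$ for each $j$, that is, $\bE(l)\to0$. Now $\tilde p=l^2p(\xi_*+l\,\cdot)$ satisfies
\[\tilde p(0)=1,\qquad\int_{B_1}\tilde p\to0,\qquad\Delta\tilde p\geq-C\tilde p-o(1)\ \text{ in }B_1,\]
by \eqref{boch}. This contradicts the mean value inequality.

Thus $p\leq CR^{-2}$ on $B_{R/2}$. By \eqref{q} and Lemma \ref{coord}, $q+|\nabla h|\leq C/R$ on $B_1$. This gives \eqref{est} with the constant $h(0)$. \qed

\section{The proof of Theorem \ref{counter}}\label{sec-counter}
We arrange that the effective potential has a valley, parametrized by $\R^2$, which winds towards $\bar u$. The walls of the valley are much higher than its floor, and they trap a vortex.

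\begin{description}\item[Step 1]\end{description}
For $t\in\R^2$ let $\jb t=(1+|t|^2)^{1/2}$ and $\vartheta(t)=\jb t\,t$. The map $\vartheta$ is a diffeomorphism of $\R^2$ with $\jb t|v|\leq|d\vartheta(t)v|\leq2\jb t|v|$. Write $y=(\zeta,\omega)\in\R^3\times\mathbb C^2=\R^7$ and define
\[Z(t)=\Big(\frac{(t,1)}{\jb t^2},\frac{e^{i\vartheta_1(t)}}{\jb t},\frac{e^{i\vartheta_2(t)}}{\jb t}\Big),\qquad t_0(y)=\frac{(\zeta_1,\zeta_2)}{|\zeta|^2},\qquad g(y)=|y-Z(t_0(y))|.\]
Then $|Z(t)|=\sqrt3/\jb t$, $|dZ|\leq C$ and $t_0(Z(t))=t$. Let $\beta(x)=e^{-1/x}$ for $x>0$ and $\beta(x)=0$ for $x\leq 0$. Set
\[f(y)=\beta(|\zeta|^{1/4})\,g(y)^2+\beta(|\zeta|)+\beta(|\omega|^2-3|\zeta|^2),\]
the first term being zero for $\zeta=0$. The derivatives of $g^2$ grow at most like powers of $1/|\zeta|$ as $\zeta\to0$, so $f\in C^\infty(\R^7)$. It vanishes only at $0$, and $f(Z(t))=e^{-\jb t}$.

Suppose $\zeta\neq0$ and $g<c_0\jb{t_0}^{-2}$, with $c_0$ small. Then $||\zeta|^{-1}-\jb{t_0}|\leq Cc_0$, and $\jb{t_0}\omega_je^{-i\vartheta_j(t_0)}$ is close to $1$. Define $t(y)$ by
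\[\vartheta_j(t(y))=\vartheta_j(t_0)+\mathrm{Arg}\big(\omega_je^{-i\vartheta_j(t_0)}\big),\qquad j=1,2.\]
The differential of the right side is $d\arg\omega_j$, whose norm is at most $C\jb{t_0}$. Hence $t(Z(t))=t$ and, on this set,
\begin{equation}\label{tube0}
|dt|\leq C,\quad|t-t_0|+|y-Z(t)|\leq Cg,\quad|dg|\leq C\jb t^2,\quad f\geq c\big(e^{-\jb t}+e^{-\jb t^{1/4}}g^2\big).
\end{equation}

\begin{description}\item[Step 2]\end{description}
Write $u=(p,w)\in\R\times\R^7$ and $a_\pm=(\pm1,0)$. Let $b$ be a smooth odd function, zero on $[0,\frac12]$ and negative on $(\frac12,\infty)$. Take $\Phi\in C_c^\infty(B_3)$, odd in $p$, with
\[\Phi=p-\tfrac13p^3+\tfrac12b(p)|w|^2\quad\text{on }\bar B_2 .\]
Its only critical points in $\bar B_2$ are a nondegenerate minimum at $a_-$ and a nondegenerate maximum at $a_+$. Let $G_0$ be smooth and radial, zero on $\bar B_2$, positive elsewhere, and equal to $|u|^2$ outside $B_3$. The potential $W_1=\frac12|\nabla\Phi|^2+G_0$ has $\sigma=\frac43$, the minimal connection $\bar u=(\tanh s,0)$, and the effective potential
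\begin{equation}\label{bog}
\cW_1(v)=\int_\R\tfrac12|v'-\nabla\Phi(v)|^2+G_0(v).
\end{equation}

For small $y\in\R^7$ let $Y(y)$ solve $Y'=\nabla\Phi(Y)$ with $Y(0)=(0,y)$. It connects $a_-$ to $a_+$, and it equals $(\tanh s,y)$ while $|p|\leq\frac12$. The translates $Y(y)(\cdot-h)$ form a smooth $8$-dimensional manifold on which $\cW_1=0$. The Hessian of $\cW_1$ at $\bar u$ is $\|z'-D^2\Phi(\bar u)z\|^2$, and its kernel is exactly the tangent space of this manifold. Nearest point projection in $L^2$ therefore gives, for some $\eta>0$, coordinates
\[v=(Y(y)+z)(\cdot-h),\qquad|y|<\eta,\quad\|z\|<\eta,\]
with $z$ normal to the manifold. The functions $y$, $h$ and $\|z\|$ are locally Lipschitz in $L^2$, with a uniform constant, and $\cW_1(v)\geq c\|z\|_1^2$. To see the last bound, note that it is clear if $\|z'\|$ is large. Otherwise $\|z\|_\infty$ is small and we use the Hessian.

Let $\kappa=\eta/4$. Take smooth nonnegative cutoffs $\chi_1(p)$, even and supported in $(-\frac12,\frac12)$ with $\chi_1(0)>0$, and $\chi_2(w)$, supported in $B_{5/2}$ and equal to $1$ on $\bar B_2$. Define
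\[W=W_1+G,\qquad G(p,w)=\chi_1(p)\chi_2(w)f(w/\kappa).\]
This potential is smooth, even in $p$, and satisfies ${\bf H}_1$ and ${\bf H}_2$ with $\sigma=\frac43$. By \eqref{bog}, a connection of energy $\frac43$ solves $v'=\nabla\Phi(v)$ and has $G_0(v)=G(v)=0$. When it crosses $p=0$ it must have $w=0$. So it is a translate of $\bar u$, and ${\bf H}_3$ holds.

Evaluate $t_0,t,g$ at $y/\kappa$, fix $c_0\leq\kappa/2$ small, and set
\[S(t,h)=Y(\kappa Z(t))(\cdot-h),\qquad\bd(v)=\|z\|+g,\qquad\cT=\{v:\zeta\neq0,\ \bd(v)<c_0\jb{t_0}^{-2}\}.\]
We have $\int G(Y(y))=cf(y/\kappa)$. Also $\sqrt G$ is Lipschitz, since $G\geq0$ has bounded Hessian. Thus $\cW(v)\geq c(\|z\|_1^2+f(y/\kappa))$. By \eqref{tube0}, on the tube $\cT$ and with differentials taken in $L^2$,
\begin{gather}
|dt|+|dh|\leq C,\qquad|d\bd|\leq C\jb t^2,\label{T1}\\
\cW(v)\geq ce^{-\jb t}+ce^{-\jb t^{1/4}}\big(\bd^2+\|v-S(t,h)\|_1^2\big).\label{T2}
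\end{gather}
Finally,
\begin{equation}\label{T3}
\|dS\|\leq C,\qquad\cW(S(t,h))=ce^{-\jb t},\qquad\cW(v+z)\leq2\cW(v)+C\|z\|_1^2 .
\end{equation}
The last inequality holds for all $v$ and $z$, because $\cW(v-z)\geq0$ and $D^2W$ is bounded.

\begin{description}\item[Step 3]\end{description}
Let $O=(-R,R)^2$ with $R$ large. By the direct method there is $u:\R\times O\to\R^8$ that minimizes $\int_O\be_u$ with the boundary values
\[u(\cdot,\xi)=S\big((3\log R)\,\xi/|\xi|,0\big),\qquad\xi\in\partial O.\]
Projection onto $\bar B_3$ shows $|u|\leq3$. By interior estimates, $U(\xi)=u(\cdot,\xi)$ is a $C^1$ map from $O$ to $\bar u+L^2$. On almost every line parallel to an axis it is absolutely continuous up to $\partial O$, with the prescribed values. All segments below are taken on such lines or on $\partial O$. For a region $P$ and a finite union of segments $\Gamma$ put
\[E(P)=\int_P\be,\qquad\mathcal E(\Gamma)=\int_\Gamma\tfrac12\|\dot U\|^2+\cW(U),\]
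where the dot denotes the tangential derivative. On $\partial O$ the last integrand is at most $C(\log R)^2/R^2$.

\begin{lemma}\label{curve}
For each $A\geq1$ the following holds if $r$ is large. Let $\Gamma\subset\bar O$ be connected, with length in $[r/A,Ar]$ and $r\,\mathcal E(\Gamma)\leq A(\log r)^4$. Suppose that at one point of $\Gamma$ we have $U\in\cT$, $\bd^2\leq r^{-1/2}$ and $|t|\leq A(\log r)^2$. Then on all of $\Gamma$
\begin{equation}\label{good}
U\in\cT,\qquad\bd^2\leq2r^{-1/2},\qquad\log r\leq|t|\leq CA(\log r)^2 .
\end{equation}
If moreover $\Gamma$ contains the boundary of a rectangle $P$ with sides in $[\rho,2\rho]$, where $r/A\leq\rho\leq r$, then
\begin{equation}\label{fill}
E(P)\leq C_1\big(\rho\,\mathcal E(\partial P)+(\log r)^4\big),
\end{equation}
with $C_1$ independent of $A$.
\end{lemma}
\begin{proof}
Follow a simple path in $\Gamma$ from the given point. As long as $U\in\cT$, \eqref{T1} and the Cauchy--Schwarz inequality give the upper bound on $|t|$. In particular $e^{\jb t^{1/4}}=r^{o(1)}$. By \eqref{T1} and \eqref{T2}, the variation of $\bd^2$ is at most
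\[r^{o(1)}\int\sqrt{\cW(U)}\,\|\dot U\|\leq r^{-1/2}.\]
So $\bd$ stays far below $c_0\jb{t_0}^{-2}$ and the path never leaves $\cT$. By \eqref{T2}, the variation of $e^{-\jb t/2}$ is at most $C\mathcal E(\Gamma)$, and its minimum is at most $C(A\,\mathcal E(\Gamma)/r)^{1/2}$. Thus $e^{-\jb t/2}\leq r^{-2/3}$, which completes \eqref{good}.

For \eqref{fill} we construct a competitor. After a bi-Lipschitz change of variables we may take $P=B_\rho$. Put $\alpha=\rho\,\mathcal E(\partial P)$ and $l=3\log r$. In a collar of unit width interpolate linearly from $U|_{\partial P}$ to $S(t,h)|_{\partial P}$. By \eqref{T1}--\eqref{T3} this costs at most $r^{o(1)}\mathcal E(\partial P)\leq1$. In the remaining disc we use $S(t,h)$ with suitable extensions of $t$ and $h$, at the cost
\[C\int|\nabla t|^2+|\nabla h|^2+e^{-\jb t}.\]
The boundary values satisfy $\int_0^{2\pi}(|t_\theta|^2+|h_\theta|^2+\rho^2e^{-\jb t})\,d\theta\leq C\alpha$. We extend $h$ harmonically. We do the same with $t$ if the convex hull of its boundary values misses $B_l$. The cost is then at most $C(\alpha+1)$.

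Otherwise $l/3\leq|t|\leq l+C\sqrt\alpha$ on the boundary. Write $t=|t|e^{i\varphi}$. Then $l^2\int\varphi_\theta^2\leq C\alpha$, so the winding number $N$ satisfies $|N|\leq C\sqrt\alpha/l$. In a first annulus of width $\rho/4$ interpolate $|t|$ linearly to $l$. In a second one interpolate $\varphi-N\theta$ linearly to its mean $\theta_0$. This costs at most $C(\alpha+l^2)$. If $N=0$ we extend by a constant.

If $N>0$, identify the remaining disc with $\{z\in\mathbb C:|z|\leq1\}$. Fix a diffeomorphism $\Theta$ of this disc which is the identity on the boundary and has $\Theta(\frac12)=0$. Set
\[t(z)=le^{i\theta_0}\frac{\Theta(z^N)}{\max\{|\Theta(z^N)|,1/r\}} .\]
Since $z^N$ is a conformal $N$-fold cover, the Dirichlet integral is at most $CNl^2\log r\leq C(\alpha+(\log r)^4)$. We have $|t|=l$ outside a set whose area, in the original variables, is at most $C\rho^2/r^2$. So the potential term is bounded. For $N<0$ use $\bar z^{|N|}$.
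\end{proof}

\begin{description}\item[Step 4]\end{description}
We follow the vortex down to a bounded scale. For $\xi\in\bar O$ let $O_\rho(\xi)=O\cap(\xi+(-\rho,\rho)^2)$. Given constants $L$ and $K$, we call a closed rectangle $Q\subset\bar O$, with a marked corner $\xi$, \emph{$r$-admissible} if its sides lie in $[r/4,r]$ and
\begin{description}
\item[(a)] on $\partial Q$ we have $U\in\cT$ and $\bd^2\leq r^{-1/2}$, and $t$ has nonzero winding number about $0$;
\item[(b)] $r\,\mathcal E(\partial Q)\leq LK(\log r)^4$;
\item[(c)] $E(O_{3r}(\xi))\leq K(\log r)^4$.
\end{description}
By \eqref{fill}, $\bar O$ is $2R$-admissible if $K$ is large. We claim that there are $L,M,K,r_*$, independent of $R$, such that for $r_*\leq r\leq2R$ every $r$-admissible $Q$ contains an $r'$-admissible $Q'$, where $r'=r/M$. The constants are chosen in the order listed, with $M\geq40$ and with $r_*$ so large that $(\log r)^4\leq2(\log r')^4$.

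By Fubini's theorem we can cut $Q$ into rectangles with sides in $[r'/4,r']$, along segments of total energy at most $C_2E(Q)/r'$, where $C_2$ is an absolute constant. Let $\Gamma$ be the union of these segments and $\partial Q$. By (a), on $\partial Q$ the modulus $|t|$ is bounded by the length of the loop $t(\partial Q)$. By (b) this length is at most $C\sqrt{LK}(\log r)^2$. So Lemma \ref{curve} applies to $\Gamma$, with $A=A(L,M,K)$. Winding numbers are additive, hence one of the small rectangles, $Q'$, satisfies (a) at scale $r'$. It also satisfies (b) if $L=4C_2$, because
\[r'\mathcal E(\partial Q')\leq(L/M+C_2)K(\log r)^4\leq LK(\log r')^4 .\]

Let $\xi'$ be a corner of $Q'$. By (c) there is $\rho\in[3r',r/10]$ such that $P=O_\rho(\xi')$ satisfies
\[\rho\,\mathcal E(\partial P)\leq\frac{K(\log r)^4}{\log(M/30)}+C(\log r)^2 .\]
The last term accounts for $\partial P\cap\partial O$. The connected set $\Gamma$ contains $\xi'$ and leaves $\bar P$, so it meets $\partial P$. Apply Lemma \ref{curve} to $\Gamma\cup\partial P$, enlarging $A$ if necessary. If $M$ and then $K$ are large, \eqref{fill} gives
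\[E(O_{3r'}(\xi'))\leq E(P)\leq K(\log r')^4.\]
This proves (c) and the claim.

We note one more consequence of \eqref{good}. If $\partial P$ meets $\partial O$, then $3\log R\leq CA(\log r)^2$. Therefore
\begin{equation}\label{inside}
d(Q',\partial O)\geq2r'\qquad\text{whenever }\ CA(\log r)^2<3\log R .
\end{equation}

\begin{description}\item[Step 5]\end{description}
Iterating the claim, we obtain nested admissible rectangles down to a scale less than $r_*$. A corner $\xi_R$ of the last one satisfies $U(\xi_R)\in\cT$ and $|t|\leq C$, with $C$ independent of $R$. The sequence of scales meets every interval $[\bar r,M\bar r)$ with $r_*\leq\bar r\leq 2R$. So \eqref{inside} gives $d(\xi_R,\partial O)\to\infty$ as $R\to\infty$.

At $\xi_R$ the definition of $\cT$ gives $|y|\geq\kappa/\jb{t_0}$ and $\|z\|\leq\kappa/(2\jb{t_0})$. The $w$-component of $Y(y)$ equals $y$ for $|s|\leq\frac12$. Hence, with $h_R=h(U(\xi_R))$,
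\[\int_{-1/2}^{1/2}|w(s+h_R,\xi_R)|^2\,ds\geq c>0 .\]
Along a subsequence, the translates $u(h_R+\cdot,\xi_R+\cdot)$ converge in $C^2_{loc}$ to a minimizer $u=(p,w)$ on $\R^3$ with $w\not\equiv0$. It is not constant, since $w$ vanishes at both wells. By the proof of Corollary \ref{seven} it is flat at infinity. If it depended on one variable only, its profile would be a minimal connection by Proposition \ref{trap} and \eqref{cyl}. Then ${\bf H}_3$ would give $w\equiv0$, a contradiction. For $n>3$ extend $u$ independently of $x_4,\dots,x_n$; the extension is a minimizer by Fubini's theorem. \qed

\end{document}
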